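\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cL}{\mathcal L}
\newcommand{\cG}{\mathcal G}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cR}{\mathcal R}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\dd}{\,\mathrm d}
\DeclareMathOperator{\osc}{osc}

\begin{document}

\title[The exact range for SDEs with distributional drift]{The exact range of well-posedness for stochastic differential equations with distributional drift}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine all exponents for which a Brownian SDE with a general drift in $L^r_tH^{-\beta}_q$ is well-posed in law and stable under approximation of the drift. They are given by $\beta\le1/2$, $\beta+d/q<1$ and $\beta+d/q+2/r\le 1$. The critical line is thus included, except for its endpoint $r=\infty$. At that endpoint we construct, in every dimension, a drift in $L^\infty_tL^d_x$ for which the equation has two classical weak solutions with different laws.
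\end{abstract}

\maketitle

{\it AMS-classification}: 60H10; 60H50; 35K10; 35R05.

\section{Introduction}

Let $W$ be a standard Brownian motion in $\R^d$, $d\ge1$, and consider
\begin{equation}\label{SDE}
\mathrm dX_t=b(t,X_t)\dd t+\mathrm dW_t,\qquad X_0=x_0,
\end{equation}
with $b\in L^r([0,T];H^{-\beta}_q)$. Here $H^{-\beta}_q$ is the Bessel potential space, $\beta\ge0$, $1<q<\infty$ and $1\le r\le\infty$. For $\beta>0$ the drift cannot be evaluated along a path. Whatever meaning is given to \eqref{SDE}, one expects the solution to be the limit in law of the solutions of
\begin{equation}\label{SDEn}
\mathrm dX^n_t=b_n(t,X^n_t)\dd t+\mathrm dW_t,\qquad X^n_0=x_0,
\end{equation}
where $b_n$ are bounded fields approaching $b$. Flandoli, Issoglio and Russo \cite{FIR} constructed such a solution, unique in law and called the \emph{virtual solution}, under the hypothesis
\[
0<\beta<\tfrac12,\qquad \tilde q:=\tfrac d{1-\beta}<q<\tfrac d\beta,\qquad b\in L^\infty([0,T];H^{-\beta}_{\tilde q}\cap H^{-\beta}_q).
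\]

We prove that a limit independent of the approximation exists for all drifts in $L^r([0,T];H^{-\beta}_q)$ \emph{if and only if}
\begin{equation}\label{range}
\beta\le\frac12,\qquad \beta+\frac dq<1,\qquad \beta+\frac dq+\frac2r\le1,
\end{equation}
see Theorem \ref{thm:range}. In this range the limit is the only solution of the martingale problem that satisfies a Krylov estimate. Equality in the last condition is the scaling-critical case. The second condition removes just one critical point for each $\beta$, namely $(q,r)=(\tilde q,\infty)$. We exclude that point by showing that \emph{uniqueness in law fails for a drift in $L^\infty_tL^d_x$}, see Theorem \ref{thm:counter}. This drift is a compactly supported gradient field which also lies in $L^1_tL^\infty_x$, so that \eqref{SDE} has its classical meaning.

The previous results on general distributional drifts in these scales are, to our knowledge, subcritical. After the work of Bass and Chen \cite{BC1,BC2} and \cite{FIR}, Zhang and Zhao \cite{ZZ} treated time independent drifts with $\beta\le1/2$ and $q>\tilde q$. Chaudru de Raynal and Menozzi \cite{CM} treated Besov drifts with $2\beta+d/q+2/r<1$. Hao and Zhang \cite{HZ} extended the subcritical theory, reaching $L^r_tB^{-1/2}_{q,1}$ with $d/q+2/r<1/2$. Critical and supercritical distributions were handled in \cite{HZ,GP,KV,CHZ}, where the distributional part of the drift is divergence free. For $\beta>1/2$ one can solve the equation after enriching $b$ with additional data \cite{DD,CC}; Kremp and Perkowski \cite{KP} showed that uniqueness may fail without such data.

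For function valued drifts the subcritical case is due to Krylov and R\"ockner \cite{KR}. The critical line with $r<\infty$ was settled, for $d\ge3$, by R\"ockner and Zhao \cite{RZ}; see Kinzebulatov \cite{Ki} and Krylov \cite{Kr2} for larger Morrey classes. At the endpoint $L^\infty_tL^d_x$ the results of \cite{RZ} require smallness, continuity in time or a condition on the divergence. The general case is left open there, and also in \cite{BFGM}. Non-uniqueness in law was known in supercritical spaces, see Galeati and Gerencs\'er \cite{GG} and L\"u and R\"ockner \cite{LR}. Recently Luo and Zhao \cite{LZ} found a divergence free drift in $L^\infty_tL^d_x$ with no strong solution, but their equation has a unique law. Hess-Childs and Rowan \cite{HR} showed that pathwise uniqueness can fail at any negative H\"older regularity. For this reason we only discuss laws.

The Zvonkin transform of \cite{FIR} needs a uniform bound on the gradient of the solution of a Kolmogorov equation, and we have no such bound on the critical line. We assume instead that $b$ is, at small scales, a small multiplier from a parabolic Sobolev space of order $1/2$ to its dual. The choice of this pair of spaces comes from the weakly form-bounded vector fields of Sem\"enov \cite{Se} and Kinzebulatov and Sem\"enov \cite{KS}. Their condition is imposed on $|b|$, whereas ours is imposed on $b$ and makes sense for time dependent distributions. The counterexample uses von Neumann's idea \cite{vN} of correcting errors by repeated majority votes. It is also akin to Nadirashvili's example \cite{Na} for measurable diffusion coefficients, in which two regularizations have different limits.

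In Section \ref{sec:PDE} we introduce the class of drifts and solve the Kolmogorov equation. Section \ref{sec:sol} proves existence, uniqueness and convergence of approximations. Section \ref{sec:sharp} contains the counterexamples and the proof that \eqref{range} is the exact range.

\section{The Kolmogorov PDE}\label{sec:PDE}

\subsection{Setting and preliminaries}
Drifts are defined on $\R^{1+d}$; a drift given on $[0,T]$ is extended by zero. We put $\cL=\partial_t+\frac12\Delta$. For $z=(t,x)$ we write $|z|=|t|^{1/2}+|x|$, and likewise for the Fourier variable $\zeta=(\tau,\xi)$. The open ball $Q_\rho(z)$ of this metric has volume $c\rho^{d+2}$. We fix $\chi\in C_c^\infty(Q_2(0))$ equal to $1$ on $Q_1(0)$. Its rescaled translate $\chi_{z,\rho}$ is supported in $Q_{2\rho}(z)$ and equals $1$ on $Q_\rho(z)$. By $C_b^\infty$ we mean the smooth functions with all derivatives bounded. For $\rho>0$ set
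\begin{gather*}
\|h\|_V^2=\iint\frac{|h(z)-h(z')|^2}{|z-z'|^{d+3}}\dd z\dd z',\qquad
\|h\|_{V,\rho}^2=\|h\|_V^2+\rho^{-1}\|h\|_{L^2}^2,\\
N_\rho(\phi)=\|\phi\|_\infty+\rho^{3/4}\sup_{z\ne z'}\frac{|\phi(z)-\phi(z')|}{|z-z'|^{3/4}}.
\end{gather*}
By Plancherel's theorem and homogeneity,
\begin{equation}\label{fourier}
\|h\|_{V,\rho}^2\asymp\int(\rho^{-1}+|\zeta|)\,|\hat h(\zeta)|^2\dd\zeta,
\end{equation}
with constants depending only on $d$.

\begin{lemma}\label{lm:basic}
For every $\rho>0$ the following hold.
\begin{itemize}
\item[(i)] $\|\phi h\|_{V,\rho}\le CN_\rho(\phi)\|h\|_{V,\rho}$.
\item[(ii)] If $h$ is supported in a ball of radius $L\rho$, then $\|h\|_{V,\rho}\le C_L\|h\|_V$.
\item[(iii)] $\|\phi\chi_{z,\rho}\|_V\le C\rho^{(d+1)/2}N_\rho(\phi)$.
\end{itemize}
\end{lemma}

\begin{proof}
For (i) we use
\[
|(\phi h)(z)-(\phi h)(z')|\le N_\rho(\phi)\Big(|h(z)-h(z')|+2|h(z)|\min\{1,|z-z'|/\rho\}^{3/4}\Big)
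\]
and $\int\min\{1,|z|/\rho\}^{3/2}|z|^{-d-3}\dd z=C/\rho$. For (ii), restrict the integral defining $\|h\|_V$ to $z$ in the ball and $z'$ in the surrounding shell of outer radius $2L\rho$. Item (iii) follows from (i) and scaling.
\end{proof}

For a distribution $b=(b^1,\dots,b^d)$ on $\R^{1+d}$ and $R>0$ let
\[
[b]_R=\sup\big\{|\langle b^i,gh\rangle|:\ i\le d,\ z\in\R^{1+d},\ g,h\in C_c^\infty(Q_R(z)),\ \|g\|_V,\|h\|_V\le1\big\}.
\]
The constant $\delta_0=\delta_0(d)>0$ below is fixed after Lemma \ref{lm:schauder}.

\begin{assumption}\label{ass}
There is $R>0$ such that $[b]_R\le\delta_0$.
\end{assumption}

\begin{definition}\label{def:adm}
A sequence of bounded Borel fields $b_n$ is an \emph{admissible approximation} of $b$ if, for some $R>0$, we have $[b_n]_R\le\delta_0$ for all $n$, and if for every ball $Q$
\[
\varepsilon_n(Q):=\sup\{|\langle b_n-b,h\rangle|:\ h\in C_c^\infty(Q),\ \|h\|_V\le1\}\longrightarrow0 .
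\]
\end{definition}

The next result shows that Assumption \ref{ass} covers the critical Sobolev and Besov spaces. For embeddings, duality and interpolation in these spaces we refer to \cite{Tr}.

\begin{proposition}\label{pr:examples}
Let $\beta+d/q<1$ and define $r_0<\infty$ by $\beta+d/q+2/r_0=1$. Let $Z$ be one of the spaces
\[
H^{-\beta}_q\ \ (0\le\beta\le\tfrac12,\ q<\infty),\qquad B^{-\beta}_{q,\infty}\ \ (0<\beta<\tfrac12),\qquad B^{-\beta}_{q,2}\ \ (\beta=\tfrac12),
\]
where $q=\infty$ is allowed in the last two. Then for $R\le1$
\begin{equation}\label{embed}
[b]_R\le C\sup_{s\in\R}\|b\|_{L^{r_0}((s-R^2,s+R^2);Z)}.
\end{equation}
In particular every $b\in L^{r_0}([0,T];Z)$ satisfies Assumption \ref{ass}. If $d\ge2$, then \eqref{embed} also holds for $Z=H^{-\beta}_{d/(1-\beta)}$, $0\le\beta\le\frac12$, with $r_0=\infty$.
\end{proposition}

\begin{proof}
By Sobolev embedding we may increase $q$ and $\beta$ while keeping $\beta+d/q$ fixed. If $r_0<\infty$ and $q\le2d$, we raise $q$ slightly above $2d$, which keeps $\beta<1/2$. If $r_0=\infty$, we raise $q$ to $2d$. So we may assume $q\ge2d$ and $q>2$. Put $1/k=1/2-1/q$; then $H^{d/q}_2\subset L^k$.

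Let $g,h\in C_c^\infty(Q_R(z))$. For $0\le s\le1/2$ we have $(1+|\tau|)^{1/2-s}(1+|\xi|)^{2s}\le C(1+|\zeta|)$. Hence \eqref{fourier}, Lemma \ref{lm:basic}(ii) and the Hilbert space valued Sobolev embedding in time give
\begin{equation}\label{mixed}
\|h\|_{L^{m(s)}(\R;H^s_2)}\le C\|h\|_V,\qquad \frac1{m(s)}=\frac14+\frac s2 .
\end{equation}
Let $Z_*=B^\beta_{2,1}$ if $Z=B^{-\beta}_{q,\infty}$, and $Z_*=H^\beta_2$ otherwise. At each fixed time,
\[
|\langle b,gh\rangle|\le C\|b\|_Z\big(\|g\|_{Z_*}\|h\|_{L^k}+\|g\|_{L^k}\|h\|_{Z_*}\big).
\]
For $Z=H^{-\beta}_q$ this follows by duality from the Kato--Ponce inequality \cite{GO}, which bounds $\|gh\|_{H^\beta_{q'}}$ by a constant times the bracket, since $1/q'=1/2+1/k$. In the Besov cases the same bound for the norm of $gh$ in $B^\beta_{q',1}$ or $B^{1/2}_{q',2}$ follows from the description of these norms by first differences and H\"older's inequality.

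By \eqref{mixed}, $\|h\|_{L^{m(d/q)}L^k}\le C\|h\|_V$ and $\|g\|_{L^{m(\beta)}Z_*}\le C\|g\|_V$. When $Z_*=B^\beta_{2,1}$, use \eqref{mixed} with $s=0$ and $s=1/2$, together with $\|g\|_{B^\beta_{2,1}}\le C\|g\|_{L^2}^{1-2\beta}\|g\|_{H^{1/2}_2}^{2\beta}$. Finally $1/r_0+1/m(\beta)+1/m(d/q)=1$, and H\"older's inequality in time proves \eqref{embed}.
\end{proof}

\begin{remark}\label{rem:small}
Lemma \ref{lm:basic}(ii) gives $[c]_R\le CR\|c\|_\infty$ for bounded $c$. So for $d\ge2$, Assumption \ref{ass} holds for fields that are small in $L^\infty_tH^{-\beta}_{\tilde q}$ and for all fields in $C([0,T];H^{-\beta}_{\tilde q})$, with $0\le\beta\le1/2$. If $\int|b|\phi^2\le\delta\|(\mu-\Delta)^{1/4}\phi\|_{L^2}^2$ for all $\phi$, as in \cite{KS}, then $[b]_R\le C\delta$ for $R\le\mu^{-1/2}$. We do not try to match the explicit smallness constants of \cite{KS}.
\end{remark}

The Brownian rescaling $b\mapsto\ell\,b(\ell^2t,\ell x)$ turns $[b]_R$ into $[\,\cdot\,]_{R/\ell}$. In the rest of this section and in Section \ref{sec:sol} we therefore take $R=2$.

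Let $\kappa=\frac{d+1}2-\frac14$, and let $\cY$ be the Banach space of distributions $f$ with finite norm
\[
\|f\|_{\cY}=\sup\big\{\rho^{-\kappa}|\langle f,h\rangle|:\ 0<\rho\le1,\ z\in\R^{1+d},\ h\in C_c^\infty(Q_\rho(z)),\ \|h\|_V\le1\big\}.
\]
We denote by $\cY_0$ the closure of $C_c^\infty(\R^{1+d})$ in $\cY$. A partition of unity at scale $\rho$ and Lemma \ref{lm:basic} give
\begin{equation}\label{Ytest}
|\langle f,h\rangle|\le C_L\rho^\kappa\|f\|_\cY\|h\|_V\qquad\text{for }h\in C_c^\infty(Q_{L\rho}(z)),\ \rho\le1.
\end{equation}
Thus a different upper bound on $\rho$ yields an equivalent norm, and $\cY$ is not affected by the rescaling. Lemma \ref{lm:basic} also gives, for smooth $\phi$,
\begin{equation}\label{Ymult}
\|f\|_\cY\le C\|f\|_\infty,\qquad \|\phi f\|_\cY\le CN_1(\phi)\|f\|_\cY .
\end{equation}
Taking $g=\chi_{z,\rho}$ in the definition of $[b]_2$, we get
\begin{equation}\label{bY}
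|\langle b,h\rangle|\le C[b]_2\,\rho^{\kappa+1/4}\|h\|_V\qquad\text{for }h\in C_c^\infty(Q_\rho(z)),\ \rho\le1.
\end{equation}
In particular $\|b\|_\cY\le C[b]_2$.

Throughout, $b^{(k)}$ denotes the convolution of $b$ with a sequence of nonnegative, compactly supported mollifiers on $\R^{1+d}$.

\begin{lemma}\label{lm:approx}
Let $[b]_2\le\delta_0$. The fields $b^{(k)}$ belong to $C_b^\infty$ and form an admissible approximation. For every admissible approximation $(b_n)$ and every $\phi\in C_c^\infty$ we have $\phi b_n\to\phi b$ in $\cY$. In particular $\phi b\in\cY_0$.
\end{lemma}

\begin{proof}
By \eqref{bY} all derivatives of $b^{(k)}$ are bounded. Translation invariance gives $[b^{(k)}]_2\le[b]_2$. For $\phi\in C_c^\infty$ the functional $\phi b$ is continuous for $\|\cdot\|_{V,1}$, so that $\int(1+|\zeta|)^{-1}|\widehat{\phi b}|^2\dd\zeta<\infty$. Mollifications converge in this norm. Choosing $\phi=1$ near $\overline Q$ proves admissibility.

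Now let $(b_n)$ be admissible and let $Q$ contain the support of $\phi$. By \eqref{bY} and Lemma \ref{lm:basic},
\[
\|\phi(b_n-b)\|_\cY\le C_\phi\sup_{0<\rho\le1}\min\{\rho^{1/4},\rho^{-\kappa}\varepsilon_n(Q)\}\longrightarrow0.\qedhere
\]
\end{proof}

\subsection{Existence}
Let $\cG f=G*f$, where $G(t,x)=\mathbf 1_{t<0}\,(2\pi|t|)^{-d/2}\exp(t-|x|^2/2|t|)$. For $f\in C_b^\infty$, the function $\cG f$ is the unique bounded solution of $u-\cL u=f$.

\begin{lemma}\label{lm:schauder}
There is $C_0=C_0(d)$ such that for all $f\in C_b^\infty$ and all $b$
\[
N_1(\cG f)\le C_0\|f\|_\cY,\qquad \|b\cdot\nabla\cG f\|_\cY\le C_0[b]_2\|f\|_\cY .
\]
\end{lemma}

\begin{proof}
We may assume $\|f\|_\cY=1$.

\textbf{Step 1} (dyadic pieces). Write $G=\sum_{j\ge-1}G_j$, where $G_{-1}=(1-\chi_{0,1})G$ is a Schwartz function and $G_j=(\chi_{0,2^{-j}}-\chi_{0,2^{-j-1}})G$ for $j\ge0$. The latter is supported in $Q_{2^{1-j}}(0)$ and satisfies $|\partial_t^a\nabla^kG_j|\le C_{a,k}2^{j(d+2a+k)}$. Put $u_j=G_j*f$. Since $\kappa+\frac{d+1}2=d+\frac34$, Lemma \ref{lm:basic}(iii) and \eqref{Ytest} give
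\begin{equation}\label{blocks}
\|\partial_t^a\nabla^ku_j\|_\infty\le C_{a,k}2^{j(2a+k-3/4)}.
\end{equation}
For $j=-1$ this follows by splitting $G_{-1}$ with a partition of unity at scale $1$. Consequently $|u_j(z)-u_j(z')|\le C2^{-3j/4}\min\{1,2^j|z-z'|\}$. Summing over $j$ proves the first estimate.

\textbf{Step 2} (the gradient). We claim that
\begin{equation}\label{grad}
\|\chi_{z,\rho}\nabla\cG f\|_V\le C\rho^\kappa,\qquad 0<\rho\le1.
\end{equation}
Choose $J\ge0$ with $2^{-J-1}<\rho\le2^{-J}$. For $j<J$, \eqref{blocks} gives $N_\rho(\nabla u_j)\le C2^{j/4}$. By Lemma \ref{lm:basic}(iii) these terms contribute at most $C\rho^{(d+1)/2}2^{J/4}\le C\rho^\kappa$.

The remaining terms add up to $H*f$, where $H=\sum_{j\ge J}\nabla G_j$ is supported in $Q_{4\rho}(0)$. Integration by parts gives $|\widehat{\nabla G_j}(\zeta)|\le C2^{-j}(1+2^{-j}|\zeta|)^{-2}$, and therefore
\[
|\hat H(\zeta)|\le C(\rho^{-1}+|\zeta|)^{-1}.
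\]
On $Q_{2\rho}(z)$ we have $H*f=H*f'$ with $f'=\chi_{z,6\rho}f$. By \eqref{Ytest} and Lemma \ref{lm:basic}(i), $|\langle f',h\rangle|\le C\rho^\kappa\|h\|_{V,\rho}$ for all test functions $h$. By \eqref{fourier} this means that
\[
\int(\rho^{-1}+|\zeta|)^{-1}|\widehat{f'}(\zeta)|^2\dd\zeta\le C\rho^{2\kappa}.
\]
Hence $\|H*f'\|_{V,\rho}\le C\rho^\kappa$, and Lemma \ref{lm:basic}(i) completes the proof of \eqref{grad}.

\textbf{Step 3} (the product). For $h\in C_c^\infty(Q_\rho(z))$ and $\rho\le1$,
\[
|\langle b\cdot\nabla\cG f,h\rangle|\le\sum_i|\langle b^i,(\chi_{z,\rho}\partial_i\cG f)\,h\rangle|\le C[b]_2\,\rho^\kappa\|h\|_V.\qedhere
\]
\end{proof}

We now fix $\delta_0=1/(2C_0)$. The following statement solves $u-\cL u-b\cdot\nabla u=f$ in the form in which we need it. It only multiplies $b$ by smooth functions.

\begin{proposition}\label{pr:PDE}
Let $[b]_2\le\delta_0$ and $f\in C_c^\infty$. There are a bounded continuous function $u^f$ and functions $\phi_k\in C_c^\infty$ such that $\phi_k\to u^f$ uniformly and
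\[
\phi_k-\cL\phi_k-b\cdot\nabla\phi_k\longrightarrow f\qquad\text{in }\cY.
\]
\end{proposition}

\begin{proof}
If $F\in C_c^\infty$, then $\cG F$ is a Schwartz function, hence a limit of test functions in the Schwartz topology. By \eqref{Ymult} and Lemma \ref{lm:approx}, $\mathcal KF:=b\cdot\nabla\cG F$ belongs to $\cY_0$. By Lemma \ref{lm:schauder}, $\mathcal K$ extends to an operator on $\cY_0$ of norm at most $1/2$. Put $F=\sum_{n\ge0}\mathcal K^nf$ and choose $F_k\in C_c^\infty$ converging to $F$ in $\cY$. The functions $u_k=\cG F_k$ converge uniformly, by Lemma \ref{lm:schauder}, and
\[
u_k-\cL u_k-b\cdot\nabla u_k=F_k-\mathcal KF_k\longrightarrow f .
\]
By \eqref{Ymult} we may replace each $u_k$ by a sufficiently close test function.
\end{proof}

\section{The solution}\label{sec:sol}

\subsection{Definition and uniqueness}
Let $X$ be the canonical process on $C([0,\infty);\R^d)$, with filtration $(\cF_t)$, and put $I_t(f)=\int_0^tf(s,X_s)\dd s$. As in \cite{ZZ,HZ}, we give a meaning to the drift through a Krylov estimate.

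\begin{definition}\label{def:sol}
Let $b$ satisfy Assumption \ref{ass}. A probability $\PP$ with $\PP(X_0=x_0)=1$ is a \emph{solution} of \eqref{SDE} if the following hold.
\begin{itemize}
\item[(i)] For each $t$ there is $K_t$ such that $\E\sup_{s\le t}|I_s(f)|\le K_t\|f\|_\cY$ for all $f\in C_c^\infty(\R^{1+d})$. The continuous adapted process $I(f)$ is then defined, by continuity, for every $f\in\cY_0$.
\item[(ii)] For each $\phi\in C_c^\infty(\R^{1+d})$ the process $\phi(t,X_t)-I_t(\cL\phi+b\cdot\nabla\phi)$ is a martingale.
\end{itemize}
\end{definition}

Item (ii) is meaningful by Lemma \ref{lm:approx}.

\begin{proposition}\label{pr:unique}
Under Assumption \ref{ass} there is at most one solution for each $x_0$.
\end{proposition}

\begin{proof}
Let $f\in C_c^\infty$. Apply (ii) to the functions $\phi_k$ of Proposition \ref{pr:PDE} and pass to the limit using (i). We find that $u^f(t,X_t)+I_t(f-u^f)$ is a martingale. After an integration by parts, so is the bounded process $e^{-t}u^f(t,X_t)+\int_0^te^{-s}f(s,X_s)\dd s$. Therefore
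\[
\E\Big[\int_s^\infty e^{s-t}f(t,X_t)\dd t\,\Big|\,\cF_s\Big]=u^f(s,X_s),
\]
where $u^f$ does not depend on $\PP$. Take $f_k(t,x)=e^{t-s}a_k(t)g(x)$, where $g\in C_c^\infty(\R^d)$ and $a_k$ approximates the Dirac mass at $t'>s$. For every bounded $\cF_s$-measurable $\Phi$ we obtain
\[
\E[\Phi\, g(X_{t'})]=\lim_k\E[\Phi\,u^{f_k}(s,X_s)].
\]
By induction on the number of times, this determines the finite dimensional distributions.
\end{proof}

\subsection{The solution as limit of classical solutions}
For a bounded Borel drift the SDE has a unique law, given by Girsanov's theorem.

\begin{lemma}\label{lm:krylov}
Let $c$ be a bounded Borel field with $[c]_2\le\delta_0$, and let $X$ solve \eqref{SDE} with drift $c$. For every bounded Borel $f$,
\[
\E\sup_{s\le t}|I_s(f)|\le C(d)(1+t)\|f\|_\cY .
\]
\end{lemma}

\begin{proof}
Suppose first that $c,f\in C_b^\infty$. By Schauder theory \cite[Chapter 8]{Kr1} there is $u\in C_b^\infty$ with $u-\cL u-c\cdot\nabla u=f$. Then $u=\cG F$ with $F=f+c\cdot\nabla u\in C_b^\infty$. Lemma \ref{lm:schauder} gives $\|F\|_\cY\le\|f\|_\cY+\frac12\|F\|_\cY$, hence $N_1(u)\le2C_0\|f\|_\cY$. By It\^o's formula
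\begin{equation}\label{ito}
I_t(f)=u(0,x_0)-u(t,X_t)+I_t(u)+M_t,\qquad M_t=\int_0^t\nabla u(s,X_s)\cdot\mathrm dW_s .
\end{equation}
Thus $|\E I_t(f)|\le C(1+t)\|f\|_\cY$. We apply this bound with $uf$ in place of $f$, and use It\^o's formula for $u^2$ and \eqref{Ymult}:
\begin{align*}
\E M_t^2&=\E u^2(t,X_t)-u^2(0,x_0)-2\E I_t(u^2)+2\E I_t(uf)\\
&\le\|u\|_\infty^2+C(1+t)\|uf\|_\cY\le C(1+t)\|f\|_\cY^2 .
\end{align*}
The claim follows from \eqref{ito} and Doob's inequality.

In general we mollify first $c$ and then $f$. This does not increase $[c]_2$ or $\|f\|_\cY$, and the mollifications converge boundedly almost everywhere. By Girsanov's theorem the laws on $[0,t]$ converge in total variation, and $X_s$ has a density for $s>0$. So the estimate passes to both limits.
\end{proof}

\begin{theorem}\label{thm:main}
Let $b$ satisfy Assumption \ref{ass} and let $x_0\in\R^d$. Then \eqref{SDE} has exactly one solution $\PP$ in the sense of Definition \ref{def:sol}. For every admissible approximation, the laws of the solutions of \eqref{SDEn} converge weakly to $\PP$. Moreover, under $\PP$ there is an $(\cF_t)$-Brownian motion $W$ such that
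\[
X_t=x_0+\lim_{k\to\infty}\int_0^tb^{(k)}(s,X_s)\dd s+W_t,
\]
the limit being in probability, locally uniformly in $t$.
\end{theorem}

\begin{proof}
Admissible approximations exist by Lemma \ref{lm:approx}. Take one, and let $\PP^n$ be the law of the solution of \eqref{SDEn}. Under $\PP^n$ the process $W^n=X-x_0-I(b_n)$ is a Brownian motion.

\textbf{Step 1} (tightness). Since $\|b_n\|_\cY\le C\delta_0$, Lemma \ref{lm:krylov} bounds $\E^n\sup_{s\le t}|X_s|$ uniformly in $n$. Let $L\ge t$ and let $\phi_L\in C_c^\infty$ equal $1$ on $[0,L]\times\{|x|\le L\}$. For $\varepsilon>0$,
\[
\PP^n\Big(\sup_{s\le t}|I_s(b_n-b^{(k)})|>\varepsilon\Big)\le\frac{C_t}L+\frac{C_t}{\varepsilon}\|\phi_L(b_n-b^{(k)})\|_\cY .
\]
By Lemma \ref{lm:approx},
\begin{equation}\label{close}
\lim_{k\to\infty}\limsup_{n\to\infty}\PP^n\Big(\sup_{s\le t}|I_s(b_n-b^{(k)})|>\varepsilon\Big)=0.
\end{equation}
For fixed $k$ the paths of $I(b^{(k)})$ are uniformly Lipschitz. Hence $(\PP^n)$ is tight.

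\textbf{Step 2} (identification of the limit). Let $\PP$ be the limit of a subsequence. The estimate of Lemma \ref{lm:krylov} passes to $\PP$ for $f\in C_c^\infty$, which is Definition \ref{def:sol}(i). Let $\phi\in C_c^\infty$, let $s<t$, and let $\Phi$ be a bounded continuous functional of the path up to time $s$. Put
\[
M^k_t=\phi(t,X_t)-I_t(\cL\phi+b^{(k)}\cdot\nabla\phi).
\]
With $b_n$ in place of $b^{(k)}$ this is a $\PP^n$-martingale. Hence
\[
|\E^n[\Phi\,(M^k_t-M^k_s)]|\le C\|(b_n-b^{(k)})\cdot\nabla\phi\|_\cY .
\]
Letting first $n$ and then $k$ tend to infinity gives Definition \ref{def:sol}(ii). By Proposition \ref{pr:unique} the whole sequence converges to the unique solution.

\textbf{Step 3} (the Brownian motion). By Definition \ref{def:sol}(i) and the localization of Step 1, $I(b^{(k)})$ converges in $\PP$-probability, locally uniformly, to an adapted process $A$. Put $W=X-x_0-A$. For fixed $k$ the process $I(b^{(k)})$ is a continuous function of the path. So \eqref{close} and \cite[Theorem 4.2]{Bi} show that $(X,W^n)$ under $\PP^n$ converges in law to $(X,W)$ under $\PP$. Thus $W$ is a Brownian motion, and its increments after time $s$ are independent of $\cF_s$.
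\end{proof}

\begin{remark}
The approximating sequences of \cite[Section 3.3]{FIR} converge in $L^\infty_tH^{-\beta}_q$ with $q>\tilde q$. They are admissible by \eqref{embed} and \eqref{bY}. Whenever the approximation result of \cite{FIR} applies, $\PP$ is therefore the law of the virtual solution on $[0,T]$.
\end{remark}

\section{Sharpness of the range}\label{sec:sharp}

The following notion does not depend on any particular interpretation of \eqref{SDE}.

\begin{definition}\label{def:stable}
A sequence of bounded Borel fields $b_n$ is a \emph{dominated approximation} of $b\in L^r([0,T];H^{-\beta}_q)$ if $b_n(t)\to b(t)$ in $H^{-\beta}_q$ for almost every $t$, and $t\mapsto\sup_n\|b_n(t)\|_{H^{-\beta}_q}$ belongs to $L^r(0,T)$. Equation \eqref{SDE} is \emph{stable} in $L^r([0,T];H^{-\beta}_q)$ if the solutions of \eqref{SDEn} converge in law for every $x_0$, every $b$ in this space and every dominated approximation of $b$.
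\end{definition}

Every $b$ has a dominated approximation: mollify in space and set the result to zero when $\|b(t)\|_{H^{-\beta}_q}>n$. Two dominated approximations can be interlaced, so in the stable case the limit depends only on $b$ and $x_0$.

\subsection{Heuristics and motivation}
We shall build a drift that computes a sign. During the time interval $[0,1]$ it pulls the particle to the origin, lets it meet smaller copies of the same drift, and sends it to $e_1$ or to $-e_1$ according to the majority of their answers. Each copy consults its own copies, and so on. A majority vote corrects the errors caused by the noise. Hence a sign imposed at depth $n$ reaches the top with high probability, however large $n$ is, although in the limit it is no longer visible in the drift. Only one copy is active at any time, and parabolic rescaling preserves the $L^d$ norm. The drift therefore lies in $L^\infty_tL^d_x$.

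\subsection{The construction}
In this subsection $B_a(y)$ is the closed Euclidean ball, $B_a=B_a(0)$, and $x=(x_1,x')$. We write $X^1$ for the first coordinate of $X$. It is convenient to work on $[0,1]$ with a small noise,
\begin{equation}\label{eps}
\mathrm dX_t=c(t,X_t)\dd t+\varepsilon\dd W_t,
\end{equation}
and to rescale at the end. Let $\osc_JW=\sup_{s,t\in J}|W_t-W_s|$.

Fix $\lambda\in(0,1/8]$ and $p\in(0,1/12]$, and put $\eta=p/10$. Fix $\omega\in C_c^\infty(\{|x|<2\})$ equal to $1$ on $B_{7/4}$. For a smooth compactly supported field $v$ let $\Psi_v$ be the time one map of $\dot x=v(x)$. We make the following choices, in this order.

\begin{itemize}
\item[(a)] Choose $\varepsilon>0$ such that $\PP(\varepsilon\osc_{[0,1]}W>1/32)\le\eta/24$. Put $\gamma=\eta\varepsilon\lambda/2$.
\item[(b)] For $y\in\{0,e_1,-e_1\}$ let $v_y=-M\nabla(\omega\,|x-y|^2/2)$. On $B_{3/2}$ this field equals $-M(x-y)$. Choose $M$ so large that $\Psi_{v_y}(B_{3/2})\subset B_{\lambda/8}(y)$.
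\item[(c)] Let $w=M'\nabla\big(\omega\,(x_1^2/2-x_1^4/4-|x'|^2/2)\big)$. On the invariant set $\{|x_1|\le1,|x'|\le1\}$ this field equals $M'(x_1-x_1^3,-x')$. Choose $M'$ so large that $\Psi_w$ maps $\{x\in B_1:\pm x_1\ge\gamma\}$ into $B_{1/8}(\pm e_1)$.
\item[(d)] Let $\Lambda$ be a Lipschitz constant for these four fields. Choose $\tau\in(0,1/4]$ such that $\PP(\varepsilon e^\Lambda\osc_{[0,\tau]}W>\lambda/32)\le\eta/8$.
\end{itemize}

Let $\psi\in C_c^\infty(0,\tau)$ be nonnegative with integral $1$. Suppose the drift in \eqref{eps} equals $\psi(t-s)v(x)$ on $[s,s+\tau]$, where $v$ is one of the four fields. Then Gronwall's lemma gives
\begin{equation}\label{pulse}
|X_{s+\tau}-\Psi_v(X_s)|\le\varepsilon e^\Lambda\osc_{[s,s+\tau]}W .
\end{equation}

We call \emph{cell} a field $c\in C_c^\infty((0,1)\times\{|x|<2\};\R^d)$. Put $t_i=\tau+(i-1)\lambda^2$ for $1\le i\le6$; note that $t_6+\tau<1$. Put
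\[
(y_1,y_2,y_3,y_4)=(0,\,2e_1,\,-2e_1,\,0).
\]
Given a cell $c$, we define a new cell by
\begin{equation}\label{R}
\cR c(t,x)=\psi(t)v_0(x)+\sum_{i=1}^4\frac1\lambda\,c\Big(\frac{t-t_i}{\lambda^2},\frac x\lambda-y_i\Big)+\psi(t-t_6)w(x).
\end{equation}
The six terms act during disjoint time intervals. There is no drift on $[t_5,t_6]$ or after $t_6+\tau$.

Let $D_\pm=B_{1/4}(\pm e_1)$. We denote by $\cC_\pm$ the set of cells $c$ such that, for every starting point in $B_{3/2}$, the solution of \eqref{eps} satisfies
\[
\PP(X_1\notin D_+\cup D_-)\le\eta,\qquad \PP(X_1\notin D_\pm)\le p .
\]

\begin{lemma}\label{lm:majority}
The cell $c_\pm(t,x)=\psi(t)v_{\pm e_1}(x)$ belongs to $\cC_\pm$. Moreover $\cR$ maps $\cC_+$ into $\cC_+$ and $\cC_-$ into $\cC_-$.
\end{lemma}

\begin{proof}
For the drift $c_\pm$, items (a), (b), (d) and \eqref{pulse} give $|X_1\mp e_1|\le\lambda/8+\lambda/32+1/32<1/4$ with probability at least $1-\eta$. This proves the first claim. Now let $c\in\cC_+$, and let $X$ solve \eqref{eps} with drift $\cR c$ and $X_0\in B_{3/2}$.

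\textbf{Step 1} (the good event). Let $\Gamma$ be the event on which
\begin{itemize}
\item $\varepsilon\osc_{[0,1]}W\le1/32$, and $\varepsilon\osc_{[t_i,t_{i+1}]}W\le\lambda/32$ for $1\le i\le5$;
\item the right hand side of \eqref{pulse} is at most $\lambda/32$ for $s=0$ and for $s=t_6$;
\item $|X^1_{t_6}|\ge\gamma$.
\end{itemize}
By (a), (d) and Brownian scaling, each of the first two items fails with probability at most $\eta/4$. Given $\cF_{t_5}$, the variable $X^1_{t_6}$ is Gaussian with standard deviation $\varepsilon\lambda$. So the third item fails with probability at most $\gamma/(\varepsilon\lambda)=\eta/2$. Thus $\PP(\Gamma^c)\le\eta$.

\textbf{Step 2} (the output is near $e_1$ or $-e_1$). On $\Gamma$ we have $|X_{t_1}|\le\lambda/4$, by (b) and \eqref{pulse}. During $[t_1,t_6]$ the drift vanishes outside $B_{4\lambda}\subset B_{1/2}$. Considering the last visit to $B_{1/2}$ before $t_6$, we get $|X_{t_6}|\le1/2+1/32<1$. By (c) and \eqref{pulse},
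\begin{equation}\label{read}
X_1\in D_\pm\qquad\text{on }\Gamma\cap\{\pm X^1_{t_6}>0\}.
\end{equation}
Hence $\PP(X_1\notin D_+\cup D_-)\le\eta$. This bound uses only the support of $c$, so it does not deteriorate under iteration.

\textbf{Step 3} (errors of the copies). Put $Y_i=X_{t_i}/\lambda$. We say that copy $i$ is \emph{entered} if $|Y_i-y_i|\le3/2$; this event is in $\cF_{t_i}$. The process $X_{t_i+\lambda^2s}/\lambda-y_i$, $s\in[0,1]$, solves \eqref{eps} with drift $c$ and the same $\varepsilon$. Consider the events
\begin{align*}
A_i&=\{\text{copy $i$ is entered and }Y_{i+1}-y_i\notin D_+\cup D_-\},\\
F_i&=\{\text{copy $i$ is entered and }Y_{i+1}-y_i\notin D_+\}.
\end{align*}
By the Markov property, $\PP(A_i)\le\eta$ and $\PP(F_i\mid\cF_{t_i})\le p$. Since $F_i\in\cF_{t_{i+1}}$, we have $\PP(F_i\cap F_j)\le p^2$ for $i\ne j$. Let $\Gamma'$ be the event on which $\Gamma$ holds, no $A_i$ occurs, and at most one $F_i$ occurs. Then
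\[
\PP(\Gamma'^c)\le5\eta+6p^2\le p .
\]

\textbf{Step 4} (the vote). We work on $\Gamma'$. An entered copy gives an answer $s\in\{1,-1\}$, which means that $|Y_{i+1}-y_i-se_1|\le1/4$. At most one answer equals $-1$. If instead $|Y_i-y_i|\ge5/2$, the particle does not reach the support of copy $i$, and $|Y_{i+1}-Y_i|\le1/32$. In that case we say that the copy is \emph{skipped}.

Copy $1$ is entered, because $|Y_1|\le1/4$. By induction, for $2\le i\le5$ the point $Y_i$ is within $1/4+(i-2)/32<1/2$ of $n_ie_1$, for an odd integer $n_i$. Indeed, $|n_ie_1-y_i|$ is an odd integer; copy $i$ is entered if this integer is $1$ and is skipped otherwise.

Let $s$ be the answer of copy $1$, so that $n_2=s$. If $s=1$, copy $2$ is entered and copy $3$ is skipped. If $s=-1$, copy $2$ is skipped and copy $3$ is entered. In both cases $n_4=2s+s'$, where $s'$ is the second answer. If $s'=s$, copy $4$ is skipped and $n_5=3s$. If $s'\ne s$, copy $4$ is entered and $n_5$ is its answer. Thus $n_5<0$ would require two answers equal to $-1$.

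It follows that $n_5\ge1$, so $X^1_{t_6}\ge\lambda/2-\lambda/32>0$. By \eqref{read}, $X_1\in D_+$ on $\Gamma'$. Hence $\cR c\in\cC_+$. For $c\in\cC_-$ we put $D_-$ in the definition of $F_i$, and note that $n_5>0$ requires two answers equal to $1$.
\end{proof}

\subsection{Non-uniqueness at the endpoint}

\begin{theorem}\label{thm:counter}
Let $d\ge1$, $T>0$, $m\in[1,2)$ and $p\in(0,1/12]$. There is a compactly supported gradient field
\[
b\in L^\infty([0,T];L^d)\cap L^m([0,T];L^\infty),
\]
smooth outside a closed null set of times, such that \eqref{SDE} with $x_0=0$ has two classical weak solutions $X^+$ and $X^-$ with
\[
\PP(X^+_T\cdot e_1>0)\ge1-p,\qquad \PP(X^-_T\cdot e_1<0)\ge1-p .
\]
Each of them is the limit in law of solutions of \eqref{SDEn} with smooth drifts.

Suppose in addition that $0\le\beta\le1$, $1<q<\infty$, $1\le r\le\infty$ are given, and that $\beta+d/q\ge1$ or $\beta+d/q+2/r>1$. Then we can arrange that $b\in L^r([0,T];H^{-\beta}_q)$ and that both sequences of smooth drifts are dominated approximations of $b$.
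\end{theorem}

\begin{proof}
If $X$ solves \eqref{eps} on $[0,1]$, then $\varepsilon^{-1}\sqrt T\,X_{t/T}$ solves \eqref{SDE} on $[0,T]$, with drift $(\varepsilon\sqrt T)^{-1}c(t/T,\varepsilon x/\sqrt T)$. This fixed dilation preserves all the properties in the statement. So it suffices to work with \eqref{eps}.

\textbf{Step 1} (the drift). Put $b_n^\pm=\cR^nc_\pm$. By Lemma \ref{lm:majority}, $b_n^\pm\in\cC_\pm$ for all $n$. Let $J_0=[0,1]$ and $J_{k+1}=\bigcup_{i=1}^4(t_i+\lambda^2J_k)$. These compact sets decrease, and $|J_k|=(4\lambda^2)^k$. By \eqref{R}, for $t\notin J_k$ the field $b^\pm_n(t)$ is the same for all $n\ge k$ and both signs. We call it $b(t)$, and we set $b(t)=0$ on the null set $\bigcap_kJ_k$.

For $t\in J_k\setminus J_{k+1}$, each of the fields $b(t)$ and $b_n^\pm(t)$ has the form
\begin{equation}\label{bump}
x\longmapsto\frac a\ell\,v\Big(\frac{x-y}\ell\Big),\qquad 0\le a\le\|\psi\|_\infty,\quad \lambda^k\le\ell\le1,
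\end{equation}
where $v$ is one of the four fields in (b) and (c), and $y\in\R^d$. This follows by induction, since only one term of \eqref{R} acts at any given time. The $L^d$ norm of \eqref{bump} does not depend on $\ell$. So $b$ and $b_n^\pm$ are bounded in $L^\infty_tL^d_x$. Their supremum norms are at most $g(t)$, where $g=C\lambda^{-k}$ on $J_k\setminus J_{k+1}$. We choose $\lambda$ so that $4\lambda^{2-m}<1$. Then $g\in L^m(0,1)$, and
\begin{equation}\label{L1}
\int_0^1\|b_n^\pm(t)-b(t)\|_\infty\dd t\le2\int_{J_n}g(t)\dd t\longrightarrow0.
\end{equation}

\textbf{Step 2} (two solutions). Let $X^{n,\pm}$ solve \eqref{eps} with drift $b_n^\pm$, starting from $0$. Since
\[
|X^{n,\pm}_t-X^{n,\pm}_s|\le\int_s^tg+\varepsilon|W_t-W_s|,
\]
the laws are tight. Let $X^\pm$ be a limit in law along a subsequence. The map
\[
\Theta(X)=\varepsilon^{-1}\Big(X-\int_0^\cdot b(s,X_s)\dd s\Big)
\]
is continuous on $C([0,1];\R^d)$, by dominated convergence. By \eqref{L1}, $\Theta(X^{n,\pm})-W\to0$ uniformly. Hence $\Theta(X^\pm)$ is a Brownian motion whose increments after time $s$ are independent of the path of $X^\pm$ up to $s$. In other words, $X^\pm$ is a weak solution with drift $b$. The sets $D_\pm$ are closed, so
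\[
\PP(X_1^\pm\in D_\pm)\ge\limsup_n\PP(X_1^{n,\pm}\in D_\pm)\ge1-p,
\]
where the upper limit is taken along the subsequence.

\textbf{Step 3} (negative norms). Since $v$ is the gradient of a test function, the field \eqref{bump} has norm at most $C\ell^{d/q-1}$ in $L^q$ and at most $C\ell^{d/q}$ in $H^{-1}_q$. Put $\sigma=\beta+d/q$. Interpolation gives
\[
\sup_n\|b_n^\pm(t)\|_{H^{-\beta}_q}\le C\max\{1,\lambda^{k(\sigma-1)}\},\qquad t\in J_k\setminus J_{k+1}.
\]
If $\sigma\ge1$, this is bounded. Otherwise $r<\infty$ and $2+r(\sigma-1)>0$. We then also require $4\lambda^{2+r(\sigma-1)}<1$, which puts the bound in $L^r(0,1)$. For almost every $t$ we have $b_n^\pm(t)=b(t)$ when $n$ is large. So both sequences are dominated approximations.
\end{proof}

\begin{remark}
By Step 3, a single drift lies in $L^\infty_tH^{-\beta}_{\tilde q}$ for all $\beta\in(0,1/2]$. The strict inequality $q>\tilde q$ in \cite{FIR} therefore cannot be dropped. For $d\ge2$ its small multiples satisfy Assumption \ref{ass}, by Remark \ref{rem:small}. At the endpoint the size of the drift thus matters. We do not know the value of the threshold.
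\end{remark}

\subsection{The exact range}
It remains to exclude $\beta>1/2$. This obstruction is known, see \cite{KP}. We give a short proof in the form that we need.

\begin{proposition}\label{pr:half}
Let $\beta>1/2$ and $1<q<\infty$. There are smooth bounded fields $b_n\to0$ in $L^\infty([0,T];H^{-\beta}_q)$ such that the solutions of \eqref{SDEn} with $x_0=0$ converge to a process which is not a Brownian motion.
\end{proposition}

\begin{proof}
Let $\omega$ be the cutoff used above, and put $\theta=nx_1-n^2t/2$ and $b_n=\sqrt n\,\omega\cos\theta\;e_1$. The norms of $b_n(t)$ in $L^q$ and in $H^{-1}_q$ are $O(n^{1/2})$ and $O(n^{-1/2})$ respectively. By interpolation, $b_n\to0$ in $L^\infty_tH^{-\beta}_q$. Set
\[
h_n=n^{-3/2}\omega\,(\cos\theta+\sin\theta)+\tfrac1{10}n^{-2}\omega^2(3\cos2\theta-\sin2\theta).
\]
Then $|h_n|+|\nabla h_n|=O(n^{-1/2})$ uniformly, and a direct computation gives
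\begin{align*}
\cL h_n&=-\sqrt n\,\omega\cos\theta+\tfrac12\omega^2(\sin2\theta-\cos2\theta)+O(n^{-1/2}),\\
b_n\cdot\nabla h_n&=\tfrac12\omega^2(1+\cos2\theta-\sin2\theta)+O(n^{-1/2}).
\end{align*}
By It\^o's formula for $h_n(t,X^n_t)$ and Doob's inequality,
\[
\E\sup_{t\le T}\Big|X^n_t-W_t-\frac{e_1}2\int_0^t\omega^2(X^n_s)\dd s\Big|^2=O(n^{-1}).
\]
By Gronwall's lemma, $X^n$ converges to the solution of $\mathrm dX_t=\frac12\omega^2(X_t)e_1\dd t+\mathrm dW_t$ with $X_0=0$. Its first coordinate has positive mean at time $T$.
\end{proof}

\begin{theorem}\label{thm:range}
Let $d\ge1$, $T>0$, $\beta\ge0$, $1<q<\infty$ and $1\le r\le\infty$. Equation \eqref{SDE} is stable in $L^r([0,T];H^{-\beta}_q)$ if and only if
\[
\beta\le\frac12,\qquad \beta+\frac dq<1,\qquad \beta+\frac dq+\frac2r\le1 .
\]
If these conditions hold, then for every $b$ in this space and every $x_0$ the limit of \eqref{SDEn} is the unique solution given by Theorem \ref{thm:main}. If $\beta\le1/2$ and one of the other two conditions fails, the space contains a drift for which classical weak solutions are not unique in law.
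\end{theorem}

\begin{proof}
Suppose the three conditions hold. The exponent $r_0$ of Proposition \ref{pr:examples} is then finite, and $r_0\le r$. Let $(b_n)$ be a dominated approximation of $b$. The function $\sup_n\|b_n(\cdot)\|_{H^{-\beta}_q}$ belongs to $L^{r_0}(0,T)$. By \eqref{embed} and absolute continuity of the integral, $[b]_R\le\delta_0$ and $\sup_n[b_n]_R\le\delta_0$ for small $R$. By dominated convergence and \eqref{embed}, $[b_n-b]_1\to0$. Together with \eqref{bY}, rescaled, and a partition of unity, this gives $\varepsilon_n(Q)\to0$ for every ball $Q$. So $(b_n)$ is admissible and Theorem \ref{thm:main} applies.

If $\beta>1/2$, interlace the sequence of Proposition \ref{pr:half} with the zero sequence. If $\beta\le1/2$ and another condition fails, interlace the two sequences of Theorem \ref{thm:counter}. In both cases we obtain a dominated approximation for which the laws do not converge. The last assertion is contained in Theorem \ref{thm:counter}.
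\end{proof}

\end{document}
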